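\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cut}{\backslash\backslash}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}

\begin{document}

\title{An exponential upper bound on Reidemeister moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two connected diagrams of a link, with $n$ crossings in total, are related by at most $2^{n^C}$ Reidemeister moves, where the constant $C$ does not depend on the link. It follows that the equivalence problem for links is in NEXP.
\end{abstract}

\maketitle

\section{Introduction}

Reidemeister's theorem guarantees that two diagrams of a link are joined by a finite sequence of local moves, but it says nothing about the length of this sequence. Coward and Lackenby \cite{CL} found the first explicit bound valid for all links. It is a tower of 2s of height $c^n$, where $n$ is the total number of crossings and $c=10^{1,000,000}$. As far as we know, it has remained the best bound that is uniform in the link type. In this paper, we replace the tower by a single exponential.

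\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $D_1$ and $D_2$ are connected diagrams of the same link, with at most $n\geq 2$ crossings in total, then they are related by at most $2^{n^C}$ Reidemeister moves.
\end{theorem}

Diagrams lie in the plane, and the link may be oriented or unoriented. We have not computed a value for $C$.

More is known when the link type is fixed. For the unknot, Hass and Lagarias \cite{HL} gave an exponential bound and Lackenby \cite{Lunknot} a polynomial one. Lackenby \cite{Ltype} has recently obtained a polynomial bound for each link type, with degree and coefficients depending on the link. He asks whether one polynomial serves for all links. We do not answer that question.

One can guess a sequence of moves as in Theorem \ref{main} and then check it, and so we obtain the following. The best previous bound, due to Kuperberg \cite{Kup}, was a tower of exponentials of bounded height.

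\begin{corollary}
The equivalence problem for links is in {\rm NEXP}.
\end{corollary}

Theorem \ref{main} is deduced from a statement about homeomorphisms.

\begin{theorem}\label{homeo}
There is an absolute constant $C$ with the following property. If $L_1$ and $L_2$ are equivalent non-split polygonal links, each with at most $n$ edges, then there is an orientation-preserving PL homeomorphism of $S^3$, with at most $2^{n^C}$ linear pieces, that takes $L_1$ to $L_2$.
\end{theorem}

This is sharp apart from the value of $C$. Hass, Snoeyink and Thurston \cite{HST} constructed unknotted polygons whose spanning discs all need exponentially many triangles, and any homeomorphism from a triangle to one of these has exponentially many pieces. So a polynomial bound on Reidemeister moves cannot come from an improvement of Theorem \ref{homeo}.

The tower in \cite{CL} is inherited from work of Mijatovi\'c \cite{Mij1,Mij2}. He uses a canonical hierarchy of exponential length, and each of its surfaces costs an exponential. We use a hierarchy of bounded length, all of whose surfaces have polynomial genus. The exterior of such a surface can be retriangulated with polynomially many tetrahedra, and so the exponentials do not accumulate. It is not enough to locate these surfaces in the exteriors of $L_1$ and $L_2$, because the identification between the two copies of a surface might be very complicated. We control it by passing curves through $I$-bundles until we have a pants decomposition that is short for both links. What remains is a product of Dehn twists, which we bound using linear algebra.

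Several ingredients come from earlier work. Hierarchies of bounded length are due to Jaco \cite{Jaco}. Repeated transport through $I$-bundles belongs to Haken's method, as presented by Matveev \cite{Mat}. Parallelity bundles were developed by Lackenby \cite{Lcomp,Leff}. The idea of using the embedding in $S^3$ to keep the genus polynomial is one that we recall from his 2021 lectures on unknot recognition. In the fibred case we need to bound a conjugator, as Hemion \cite{Hem}, Tao \cite{Tao} and Bell \cite{Bell} did, but with polynomial dependence on the genus.

The paper is organised as follows. Sections 2 and 3 contain quantitative PL topology. In Sections 4 and 5, we deduce Theorem \ref{main} from Theorem \ref{homeo}. Sections 6, 7 and 8 deal with normal surfaces and the pieces into which they cut a link exterior. In Sections 9 and 10, we prove Theorem \ref{homeo}, assuming a result about pseudo-Anosov maps that is established in Section 11.

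\section{Piecewise linear theory}

Fix $n\geq 2$. A quantity is \emph{small} if it is at most $n^{O(1)}$, and \emph{controlled} if it is at most $2^{n^{O(1)}}$. The implied constants in the conclusion of a lemma depend only on those in its hypotheses. Note that a controlled number raised to a small power is controlled. The letter $K$ denotes a controlled number, which may change from line to line. In an induction, $K$ never depends on the number of steps already taken.

Triangulations are simplicial, and all have a controlled number of simplices. A PL embedding is \emph{controlled} if some subdivision of its domain, with a controlled number of simplices, has each simplex mapped linearly into a simplex. A subpolyhedron is \emph{controlled} if it is a subcomplex of such a subdivision. By overlaying subdivisions, one sees that inverses and boundedly many compositions of controlled homeomorphisms are controlled.

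We view $S^3$ as the double of a tetrahedron in $\mathbb R^3$ that contains our links in its interior. If a tiny tetrahedron is removed from the second copy, the remainder embeds in $\mathbb R^3$ by a map with boundedly many linear pieces that is the identity on the first copy.

Surfaces are compact and, unless they are merely summands of another surface, have small Betti numbers. A \emph{curve} is an essential simple closed curve. A \emph{multicurve} is a union of a small number of disjoint curves.

\begin{lemma}\label{surf}
Let $F_1$ and $F_2$ be triangulated surfaces, possibly non-orientable. If a controlled homeomorphism $\partial F_1\to\partial F_2$ extends to a homeomorphism $F_1\to F_2$, then it extends to a controlled one.
\end{lemma}

\begin{proof}
After a barycentric subdivision, a triangulated disc has a straight-line embedding in the plane with convex boundary \cite{Tutte}. So it has a controlled homeomorphism to a triangle, over which boundary maps extend by coning. In general, express each component (punctured once, if it is closed) as a disc with a small number $b$ of controlled bands attached. The usual proof of the classification of surfaces puts the bands in standard position, compatibly with the given boundary map, using $O(b^2)$ slides. Each slide multiplies the total size by at most a constant. Now extend over the bands and discs.
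\end{proof}

In a 3-manifold, a regular neighbourhood of the boundary, of a controlled two-sided surface or of a controlled link has a controlled product structure. For it is a union of dual cells, and one extends over these in order of dimension, using the lemma for discs and coning.

The \emph{length} $\ell(c)$ of a curve or multicurve in a triangulated orientable surface is its least number of intersections with the edges, up to isotopy. We write $i(\cdot,\cdot)$ for geometric intersection number. A curve \emph{cuts} a subsurface if it cannot be isotoped off it. A subsurface is \emph{large} if it is not an annulus or a pair of pants.

\begin{lemma}\label{length}
\begin{enumerate}
\item For all curves $a$ and $b$, $i(a,b)\leq\ell(a)\ell(b)$.
\item A large surface is filled by a small collection of curves of controlled length. If $a_1,\dots,a_r$ fill and have controlled total length, then $\ell(c)\leq K\sum_k i(c,a_k)$ for all non-peripheral $c$.
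\item Let $Z$ be a large complementary region of a multicurve $\Gamma$, and let $a$ cut $Z$. Then $Z$ contains a non-peripheral curve $c$, chosen independently of the triangulation, with $\ell(c)\leq K(\ell(a)+\ell(\Gamma))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), draw the curves using straight normal arcs. The first part of (2) follows by applying Lemma \ref{surf} to a model surface. Now choose a Riemannian metric with convex boundary whose lengths agree with $\ell$ up to a controlled factor. Shortest representatives of curves are simple and intersect minimally \cite{FHS}. The $a_k$ therefore cut the surface into discs and boundary collars of controlled perimeter, and they cut $c$ into $\sum i(c,a_k)$ arcs. Pushing these arcs to the perimeters proves (2). In (3), take $c=a$ if $a\subset Z$. Otherwise, take a non-peripheral boundary curve of a neighbourhood of the union of $\partial Z$ and an arc of $a\cap Z$.
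\end{proof}

By (1) and (2), the length of a non-peripheral curve in a controlled essential subsurface is the same, up to a controlled factor, whether it is measured in the subsurface or in the whole surface.

\begin{lemma}\label{fill}
Let $f\colon F_1\to F_2$ be a homeomorphism of closed orientable surfaces of positive genus. Suppose that some filling collection of curves and its image both have controlled total length. Then $f$ is isotopic to a controlled homeomorphism. If $a_1$ and $a_2$ are controlled multicurves and $f(a_1)$ is isotopic to $a_2$, we may arrange that it takes $a_1$ to $a_2$.
\end{lemma}

\begin{proof}
By Lemma \ref{length}, $f$ changes lengths by at most a controlled factor. We may assume that $a_1$ is non-empty. Choose a controlled multicurve $b_1$, in minimal position with $a_1$, so that $a_1\cup b_1$ has disc complementary regions. Take a controlled representative of $f(b_1)$, and remove its bigons with $a_2$ by sliding it along $a_2$. Each slide adds a controlled amount, so the result $b_2$ is controlled. The minimal position of two multicurves is unique up to isotopy. So we may isotope $f$ to a controlled map $a_1\cup b_1\to a_2\cup b_2$, and apply Lemma \ref{surf} to the discs.
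\end{proof}

\begin{lemma}\label{collar}
Let $f$ and $f'$ be isotopic controlled homeomorphisms between closed orientable surfaces $F$ and $F'$. Then some controlled homeomorphism $F\times I\to F'\times I$ restricts to $f$ and $f'$ on the two ends.
\end{lemma}

\begin{proof}
Call such a homeomorphism a \emph{concordance}. Concordances can be stacked rather than composed. Hence a controlled number of them, all obeying the same controlled bound, combine to give a controlled one.

We may take $F'=F$ and $f'={\rm id}$. If $f$ is supported in disjoint controlled discs, or fixes a controlled graph with disc complementary regions, we obtain a concordance by coning over each ${\rm disc}\times I$. If $F$ is a sphere, then by Lemma \ref{surf}, $f$ agrees on some tiny triangle with a controlled map supported in a disc. So it is a product of two such maps.

Otherwise, fix a controlled non-separating curve $a$. Suppose first that $f$ is isotopic to the identity relative to $a$. Choose controlled arcs $b$ that cut $F\cut a$ into a disc. Move $f(b)$ to $b$ by sliding across innermost bigons. There is a controlled number of slides, and each adds a controlled amount. So the intermediate arc systems $b_k$ are uniformly controlled. By Lemma \ref{surf}, there are uniformly controlled maps $f_k$ that fix $a$ and take $b$ to $b_k$, beginning with $f$ and ending with the identity. Consecutive ones differ by a slide, a reparametrisation of the arcs and a map fixing $a\cup b$. So they are concordant.

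Suppose next that $f(a)=a$. Then $f$ becomes isotopic to the identity relative to $a$ after a controlled reparametrisation of $a$ and some full rotations of $a$. The number of rotations is controlled because $f$ is, and each gives one more layer of concordance.

In general, move $f(a)$ to $a$ across bigons and one annulus, through uniformly controlled curves $a_k$. By Lemma \ref{fill}, there are uniformly controlled maps $f_k$, isotopic to the identity, with $f_k(a)=a_k$. Consecutive ones differ by maps supported in discs and a map preserving $a$. So they too are concordant.
\end{proof}

\section{Triangulations of the 3-ball}

A 3-manifold is \emph{economical} if it has a controlled homeomorphism to a triangulation with a small number of tetrahedra. A 3-ball is \emph{standard} if it has a controlled homeomorphism to a tetrahedron. By coning, any controlled homeomorphism between the boundaries of standard balls has a controlled extension. In this section, we prove the following.

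\begin{proposition}\label{ball}
Every economical 3-ball is standard.
\end{proposition}

\begin{lemma}\label{tree}
Suppose that a triangulated ball is assembled from uniformly standard subcomplexes by repeatedly taking the union of two balls that meet in a disc. Then it is standard.
\end{lemma}

\begin{proof}
The balls $B_\nu$ that arise are indexed by the nodes of a binary tree. Remove a collar from each, using thicker collars at deeper nodes, to give nested balls $B_\nu^\circ$. Let $\nu$ have children $\nu'$ and $\nu''$. Apart from a thin outer collar, the region $B_\nu^\circ-{\rm int}(B_{\nu'}^\circ\cup B_{\nu''}^\circ)$ consists of collars on $\partial B_{\nu'}$ and $\partial B_{\nu''}$, glued along a disc. By Lemma \ref{surf}, it has a controlled homeomorphism to a cube with two smaller cubes removed. The bound does not depend on $\nu$. Choose a family of nested cubes modelled on the tree, and map each region to the corresponding one, preserving orientation. Correct the discrepancy on each common sphere in a collar, using Lemma \ref{collar}. Each region is corrected at most three times.
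\end{proof}

\begin{proof}[Proof of Proposition \ref{ball}]
Cone off the boundary of a small triangulation of the ball, to obtain a triangulation $T$ of $S^3$ with $t$ tetrahedra. King \cite[Theorem 1.6]{King} proved that $T$ is obtained from the boundary complex of a simplicial 4-polytope by fewer than $2^{401t^2}$ edge contractions, passing only through triangulations of $S^3$. Dually, a contraction amalgamates two 3-cells along their common disc. So the dual cell complex of $T$ is realised in the boundary of the polar polytope, with each cell a union of faces. Its 3-cells are standard, by Lemma \ref{tree}. Working through the cells in order of dimension, we obtain a controlled homeomorphism from $T$ to the boundary of this polytope, and hence to $S^3$.

Up to adding a collar, our ball is the complement of a tiny conical neighbourhood of the cone point. The image of this neighbourhood is star-shaped, and so its complement is standard, by pseudo-radial projection.
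\end{proof}

\section{Alexander's trick and bounded isotopies}

As in \cite{CL}, we pass from a homeomorphism to an isotopy by Alexander's trick. There, the moves are then bounded by counting diagrams, at the cost of an exponential. We count them directly.

\begin{proposition}\label{alex}
Let $L_1$ and $L_2$ be polygonal links with a small number of edges, which project to diagrams $D_1$ and $D_2$. Suppose that a controlled orientation-preserving homeomorphism $g$ of $S^3$ takes $L_1$ to $L_2$. Then $D_1$ and $D_2$ differ by a controlled number of Reidemeister moves.
\end{proposition}

\begin{proof}
In a \emph{linear motion} of a polygonal link, each vertex has constant velocity and the link stays embedded. If there are $N$ edges then, after a generic perturbation, the projection undergoes $O(N^3)$ Reidemeister moves. This is because each move occurs at a root of one of $O(N^3)$ polynomials of bounded degree. Sliding an edge across a triangle is a linear motion. So it suffices to join $L_1$ to $L_2$ by a controlled number of linear motions of controlled polygons.

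Pick a generic point $p$ in the first tetrahedron of $S^3$, and let $s_t$ be the dilation by $t$ about $p$. The image under $g$ of the cone $p*L_1$ is 2-dimensional, so it misses a tiny tetrahedron in the second half of $S^3$. Hence we may regard $g$, near this cone, as a controlled embedding in $\mathbb R^3$. Consider the links $g(s_tL_1)$, for $0<t\leq 1$.

For each edge $e$ of $L_1$, the triangle $p*e$ is divided into a controlled number of convex cells on which $g$ is linear. Call $t$ \emph{critical} if some $s_t(e)$ contains a vertex of one of these cells. The number of critical times is controlled, and between them $g(s_tL_1)$ undergoes a linear motion. In a short enough interval on either side of a critical time, the link sweeps out an embedded annulus. This is a ring of controllably many triangles and quadrilaterals, and we slide across these one at a time.

For $t$ near zero, $g(s_tL_1)$ is the image of $L_1$ under an orientation-preserving affine map. Such a map is a product of boundedly many translations, shears and positive scalings, each of which is realised by a linear motion.
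\end{proof}

\section{Proof of the main theorem}

We now deduce Theorem \ref{main} from Theorem \ref{homeo}. The homeomorphism constructed in Section 10 respects any orientations and labels on the components.

By F\'ary's theorem, each $D_j$ is the projection of a polygonal link with $O(n)$ edges. If the link is non-split, we apply Theorem \ref{homeo} and Proposition \ref{alex}.

Suppose that it is split. Lackenby \cite{Lunknot} showed that a diagram of a split link with $c$ crossings can be made disconnected by at most $(49c)^{11}$ moves. A small number of further moves makes it a distant union of diagrams of two sublinks. As in \cite[Section 7]{CL}, we now reverse these moves on each sublink separately. This gives the distant union of the two corresponding subdiagrams of $D_j$. After at most $n$ repetitions, $D_j$ has become the distant union of its non-split subdiagrams. These correspond in pairs, and we apply the non-split case to each pair. \qed

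\section{Normal surfaces}

From now on, 3-manifolds are compact irreducible submanifolds of $S^3$. In particular, they contain no closed non-orientable surfaces. A \emph{pattern} for $Y$ is a multicurve $P\subset\partial Y$ such that $\partial Y-P$ is incompressible. When we say that $(Y,P)$ is economical, we require $P$ to be simplicial in the small triangulation. A subset is \emph{clean} if it misses $P$, and isotopies in $(Y,P)$ preserve $P$. If we cut along a clean surface, the copies of its boundary are added to the pattern.

A boundary-compression disc for a surface $F$ is required to be clean, and to meet $F$ in an arc that does not cut off a clean disc. We say that $F$ is \emph{essential} if it is orientable, incompressible and boundary-incompressible, and no component is a sphere or is boundary-parallel. The pair $(Y,P)$ is \emph{simple} if it has no essential torus and no essential clean annulus. The \emph{weight} of a surface is its number of intersections with the edges.

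We quote the following from \cite[3.3.25, 4.1.36, 6.3.20, 6.3.21]{Mat} and \cite{HL}. This formulation, which allows $F$ to be disconnected, is given in \cite[Section 2]{Ltype}.

\begin{theorem}\label{normal}
Let $F$ be an essential surface in $(Y,P)$. Suppose that $Y$ is triangulated with $t$ tetrahedra and that $P$ is simplicial.
\begin{enumerate}
\item $F$ can be isotoped to a normal surface without increasing its weight.
\item If $F$ has least weight in its isotopy class, then every connected normal summand of $F$ is incompressible. None is a sphere, a clean disc, a clean boundary-parallel annulus, or a torus parallel to a clean component of $\partial Y$.
\item Every normal surface is a sum of fundamental ones, and these have weight $2^{O(t)}$.
\end{enumerate}
\end{theorem}

If $Y$ contains a clean properly embedded M\"obius band and is not a solid torus, then the frontier of a neighbourhood of the band is an essential annulus.

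\begin{corollary}\label{weight}
Let $(Y,P)$ be economical, with no essential torus and with all toral boundary components clean. Let $F$ be essential, with $|F\cap P|$ controlled. If $F$ is closed or $(Y,P)$ is simple, then $F$ is isotopic to a controlled normal surface in the small triangulation.
\end{corollary}

\begin{proof}
Give $F$ least weight. The quantity $-\chi(F)+2|F\cap P|$ is additive under normal summation. By Theorem \ref{normal} and the above remark, it is positive on each fundamental summand. So the number of summands is controlled.
\end{proof}

The next lemma is the reason for insisting on small genus. Compare \cite{Leff}.

\begin{lemma}\label{cutting}
Let $T$ be a triangulation of $Y$ with a small number $t$ of tetrahedra. Let $S$ be an orientable normal surface with controlled weight $w$. Then there is a controlled homeomorphism from $Y\cut S$ to a triangulation $T'$ whose size is bounded by a polynomial in $t$ and the Betti numbers of $S$. The copies of $\partial S$ are simplicial in $T'$, as is any simplicial pattern disjoint from $S$. A surface made of $w'$ flat triangles in $T'$ pulls back to a surface of weight $O((t+w)w')$ in $T$.
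\end{lemma}

\begin{proof}
Thicken the simplices of $T$ into handles and cut these along $S$. The pieces that lie between two parallel discs of $S$ form an $I$-bundle $B$, the \emph{parallelity bundle} \cite{Lcomp}. Its horizontal boundary $\partial_hB$ lies in the copies of $S$. The other pieces have $O(t)$ cells in total, and they meet $B$ in a union of fibres.

The complement of $\partial_hB$ in the copies of $S$ has $O(t)$ cells. So the Betti numbers of the base $E$ of $B$ are bounded linearly in $t$ and those of $S$. Choose a triangulation of $E$ of comparable size that agrees with the old cell structure wherever the other pieces are attached. By Lemma \ref{surf}, it is related to the old structure by a controlled homeomorphism that is the identity there. Lift this to $B$, extend it by the identity, and subdivide each prism into boundedly many tetrahedra. This gives $T'$.

The edges of $T$ are cut by $S$ into $O(t+w)$ segments. Each is a fibre of $B$ or lies in one of the other pieces. In either case, it becomes a union of boundedly many straight segments in $T'$. The last statement follows.
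\end{proof}

\begin{lemma}\label{maximal}
Let $(Y,P)$ be economical. Then there is a controlled normal surface $\A$, consisting of a small number of essential clean annuli, such that $Y\cut\A$ has no essential clean annulus. If $P$ is empty, the same holds with tori in place of annuli.
\end{lemma}

\begin{proof}
Work in a small triangulation $T$, with $t$ tetrahedra. Suppose that $k$ pairwise non-parallel annuli have been found, forming a normal surface of weight $w_k$. Then $k=O(t)$ by Kneser--Haken finiteness. Apply Lemma \ref{cutting}. If $T'$ contains an essential clean annulus, take one of least weight. Its fundamental summands are clean and have Euler characteristic zero, and one of them has boundary. This is an essential annulus or a M\"obius band. So $T'$ contains an essential clean annulus with at most $K$ triangles, where $K$ depends only on the size of $T'$.

Slide its boundary off the copies of the earlier annuli, and pull it back to $Y$. It is essential there, and is not parallel to any earlier annulus. Normalising the union gives $w_{k+1}\leq K(t+w_k)$. So the final weight is controlled. The argument for tori is the same.
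\end{proof}

\section{Compression bodies and $I$-bundles}

In this section, we treat the pieces that will be left at the end of the hierarchy.

\begin{lemma}\label{torus}
Suppose that a homeomorphism $h$ of $S^3$ takes one controlled torus to another. Then its restriction to the torus is isotopic to a controlled homeomorphism.
\end{lemma}

\begin{proof}
On each side of a torus in $S^3$, exactly one slope is null-homologous, and these two slopes form a basis for its first homology. They generate the left and right kernels of the form ${\rm lk}(a^+,b)$. In a basis of controlled curves, this form has controlled entries, since they are linking numbers of controlled polygons. So the two slopes have controlled length. They are respected by $h$, and Lemma \ref{fill} applies.
\end{proof}

\begin{lemma}\label{rigid}
For $j=1,2$, let $(V_j,P_j)$ be an economical simple compression body with $\emptyset\neq P_j\subset\partial_+V_j$. Let $h$ be a homeomorphism between these pairs. Then:
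\begin{enumerate}
\item $h|\partial V_1$ is isotopic to a controlled homeomorphism;
\item any controlled homeomorphism isotopic to $h|\partial V_1$ extends to a controlled homeomorphism $V_1\to V_2$.
\end{enumerate}
Statement (2) also holds for economical solid tori without a pattern.
\end{lemma}

\begin{lemma}\label{bundle}
Let $(Y,P)$ be an economical $I$-bundle over a surface $E$ with $\chi(E)\leq 0$. Suppose that $P$ lies in the vertical boundary and meets each of its components. Then there is a controlled homeomorphism to the $I$-bundle over a small triangulation of $E$, taking $P$ into the vertical boundary. Consequently:
\begin{enumerate}
\item the involution $\iota$ of $\partial Y$ that reflects each fibre is isotopic to a controlled homeomorphism;
\item a controlled homeomorphism between the boundaries of two such bundles that is isotopic to the restriction of a bundle map has a controlled extension.
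\end{enumerate}
\end{lemma}

The proof of Lemma \ref{rigid} uses Lemma \ref{bundle} only when $\partial_-V_j\neq\emptyset$, and the proof of Lemma \ref{bundle} uses Lemma \ref{rigid} only for handlebodies.

\begin{proof}[Proof of Lemma \ref{rigid}]
Call a system of disjoint compression discs \emph{complete} if it cuts $V_1$ into balls and $\partial_-V_1\times I$. Jaco and Tollefson \cite[Theorem 6.2]{JT} proved that there is a complete system consisting of vertex normal surfaces. After parallel copies are discarded, it is controlled. In a solid torus, this gives controlled normal meridian discs $D_j\subset V_j$, and $h(D_1)$ is isotopic to $D_2$.

Otherwise, choose a complete system $D$ that minimises $|D\cap P_1|$ and, subject to this, has as many discs as possible. Each disc meets $P_1$, and no two are parallel. A boundary-compression would replace one disc by two, keeping the system complete and $|D\cap P_1|$ unchanged. So $D$ is essential. By Corollary \ref{weight}, $D$ and $h(D)$ are isotopic to controlled normal surfaces $D_1$ and $D_2$. By Lemma \ref{cutting}, each $V_j\cut D_j$ consists of economical balls and products.

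(1) Take a small filling collection of controlled curves $b$ in $\partial_-V_1$. By Lemma \ref{bundle}, each $b$ is joined to $\partial_+V_1$ by a controlled annulus. Among all annuli from $b$ to $\partial_+V_1$, let $A_b$ minimise the number of intersections with $P_1$. It is essential. By Corollary \ref{weight}, $\partial A_b$ and $h(\partial A_b)$ have controlled length.

We claim that $P_1$, $\partial D_1$ and the $\partial A_b$ fill $\partial_+V_1$. Suppose that a curve $c$ can be isotoped off each of them. Being clean, it is non-trivial in $\pi_1(V_1)$. Since it misses $\partial D_1$, it is homotopic to a non-trivial loop in $\partial_-V_1$. This loop crosses some $b$ essentially. The tree dual to $b$ in its component of $\partial_-V_1$ embeds in the tree dual to $A_b$, so $c$ acts hyperbolically on the latter. Hence $c$ cannot miss $A_b$, which proves the claim. Now apply Lemma \ref{fill}.

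(2) By Lemma \ref{fill}, the given map is isotopic to a controlled one that takes $\partial D_1$ to $\partial D_2$. By Lemma \ref{collar}, it suffices to extend this new map. Extend it over the discs by Lemma \ref{surf}, over the balls by Proposition \ref{ball}, and over the products by Lemma \ref{bundle}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bundle}]
Let $\A$ be given by Lemma \ref{maximal}. We may choose the bundle structure so that $\A$ is vertical. The components of $Y\cut\A$ are solid tori and $I$-bundles over pairs of pants. They are simple, and they are economical by Lemma \ref{cutting}. Give $E$ a small triangulation containing the image of $\A$, and fix a bundle map from $Y$ to the resulting model.

On each annulus of $\A$, choose a controlled homeomorphism that is freely isotopic to this bundle map. On the boundary of each piece, Lemmas \ref{rigid}(1) and \ref{fill} give a controlled map in the correct isotopy class that respects the pattern. We may make it agree with the chosen maps on the annuli, compensating for any twisting in adjacent collars. Now Lemma \ref{rigid}(2) gives the required homeomorphism, and (1) follows.

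For (2), let the bundle map cover $\psi\colon E_1\to E_2$. Looking at the horizontal boundary, we see that $\psi$ changes the lengths of curves and arcs by at most a controlled factor. If $E_1$ is closed, then it is orientable, and $\psi$ is isotopic to a controlled map by Lemma \ref{fill}. Otherwise, we reach the same conclusion by cutting $E_1$ along controlled arcs into a disc and using Lemma \ref{surf}. Lift this controlled map to the bundles, and correct it near the boundary using Lemma \ref{collar}.
\end{proof}

\section{Surfaces of small genus}

Let $L_1$ and $L_2$ be as in Theorem \ref{homeo}. Cutting $S^3$ along planes and subdividing twice, we find small triangulations with straight simplices in which the exteriors $M_1$ and $M_2$ are subcomplexes. In this section and the next, we assume that $M_j$ is not a solid torus or $T^2\times I$.

The JSJ tori of $M_j$ can be isotoped off any union of essential tori. So they are parallel to tori provided by Lemma \ref{maximal}, and may be taken to be controlled and normal. By Lemma \ref{cutting}, the JSJ pieces are economical. Each is Seifert fibred or hyperbolic.

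Let $N$ be a hyperbolic piece of $M_1$. Let $\F$ be a union of disjoint, pairwise non-parallel, closed essential surfaces in $N$, and let $X$ be a component of $N\cut\F$.

\begin{proposition}\label{smallgenus}
There is a small number $\kappa$, independent of $\F$, with the following property. If $X$ has no essential annulus, then it contains a connected non-separating essential surface $S_X$ with non-empty boundary and $|\chi(S_X)|\leq\kappa$.
\end{proposition}

\begin{proof}
Isotope the union of $\F$ and the JSJ tori so that it has least weight in the triangulation of $M_1$. We first find a simple polygon $\gamma\subset\partial X$, with a small number of edges, that is non-zero in $H_1(S^3-{\rm int}(X))$. If $X$ meets $\partial M_1$, there is one on that torus. So assume that it does not, and let $B$ be the parallelity bundle of $X$.

We claim that every loop in $\partial_hB$ is trivial in $\partial X$. If not, some simple closed curve $\beta$ in the base of $B$ is non-trivial in $\pi_1(X)$. Replacing a one-sided curve by the boundary of its neighbourhood, we may assume that $\beta$ is two-sided. Each component of $B$ has a fibre that is a segment of an edge of the triangulation. Isotope $\beta$ so that the vertical annulus over it contains exactly one such segment. This annulus is incompressible, and so it is boundary-parallel. Push it off the segment, in the direction away from the region of parallelism. It now misses the edges, and it is parallel to an annulus in $\partial X$ that contains both ends of the segment. Exchanging these two annuli reduces the weight. This contradiction proves the claim.

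Hence $\partial_hB$ lies in disjoint discs, and $H_1(\partial X)$ is generated by simple cycles in $\partial X-{\rm int}(\partial_hB)$. This surface has a small number of cells, so these cycles may be taken to be polygons with a small number of edges. The map $H_1(\partial X)\to H_1(S^3-{\rm int}(X))$ is onto and its target is non-zero. So one of these cycles serves as $\gamma$.

Push $\gamma$ just outside $X$. Then $\gamma\cup L_1$ has a diagram with a small number of crossings. Seifert's algorithm gives a spanning surface $G$ for $\gamma$ such that $G-L_1$ has small Betti numbers. Surger $G$ along innermost discs in $\partial X$, discarding spheres, until all curves of $G\cap\partial X$ are essential in $\partial X$. Since $\partial X$ is incompressible in $S^3-L_1$, none of them bounds a disc in $G-L_1$. Therefore $|\chi(G\cap X)|\leq|\chi(G-L_1)|$. By Alexander duality, $G\cap X$ is non-zero in $H_2(X,\partial X)$. Compress and boundary-compress it, and let $S_X$ be a homologically non-trivial component. This is non-separating, and so it is not closed.
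\end{proof}

If $X$ does have an essential annulus, we set $S_X=\emptyset$. In both cases, let $X'=X\cut S_X$, with the copies of $\partial S_X$ as its pattern. The theory of Jaco--Shalen and Johannson \cite{JS,Joh} provides a union $\C$ of disjoint, pairwise non-parallel, essential clean annuli in $X'$ with two properties. Firstly, any union of disjoint essential clean annuli can be isotoped off $\C$. Secondly, each component of $X'\cut\C$ is Seifert fibred, or an $I$-bundle with its pattern in the vertical boundary, or simple. Since $N$ is hyperbolic, the Seifert fibred components are solid tori or copies of $T^2\times I$.

\begin{proposition}\label{pieces}
We may choose $\F$, with small Betti numbers, so that for every $X$, each remaining simple component $V$ of $X'\cut\C$ is a compression body whose pattern is non-empty and lies in $\partial_+V$.
\end{proposition}

\begin{proof}
Agol, Storm and Thurston \cite[Theorem 9.1]{AST} proved that the complement of the characteristic submanifold of $N\cut\F$ has $|\chi|\leq{\rm vol}(N)/v_8$, where $v_8$ is the volume of a regular ideal octahedron. The volume of $N$ is small, because it is at most a constant times the number of tetrahedra in any triangulation. Hence, whether or not $X$ has an essential annulus,
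$$|\chi(\partial V)|\leq\kappa':=2\,{\rm vol}(N)/v_8+2\kappa.$$
The number $\kappa'$ is small and does not depend on $\F$. Choose $\F$ to be maximal among families whose components all have $|\chi|\leq\kappa'$. It has a small number of components, by Kneser--Haken finiteness.

No $X$ is an $I$-bundle over a closed surface, so the pattern of $V$ is non-empty. Let $Q$ be a component of $\partial V$ that meets it. Compress $Q$ maximally into $V$, giving a compression body whose negative boundary is incompressible in $V$ \cite{Bon}. Each component $F$ of this negative boundary is incompressible in $N$ and has $|\chi(F)|\leq\kappa'$. By maximality, $F$ is parallel in $X$ to a component of $\partial X$. An incompressible surface in $F\times I$ whose boundary lies in one end is boundary-parallel \cite{Wal}. So the product region misses $S_X$ and $\C$. It therefore lies in $V$, on the side of $F$ away from $Q$. Thus $V$ is the compression body with some clean collars attached.
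\end{proof}

\section{The construction of the 2-complex}

Let $h$ be an orientation-preserving homeomorphism of $S^3$ that takes $L_1$ to $L_2$ and $M_1$ to $M_2$. We will construct controlled 2-complexes $\Sigma_j\supset\partial M_j$ with $h(\Sigma_1)=\Sigma_2$. We are free to alter $h$ by isotopies, and by homeomorphisms supported in the interior of $M_1$.

Each step inserts surfaces that are controlled and normal in a small triangulation of the manifold left by the earlier steps. By Lemma \ref{cutting}, the new complementary manifolds are again economical. There are boundedly many steps, so all the surfaces are controlled in $S^3$. Each closed surface and each $S_X$ is inserted as two parallel copies, bounding a \emph{thin product}, in which nothing further is placed.

\vskip 6pt
\noindent{\bf Step 1.} Insert the JSJ tori of $M_1$ and $M_2$, and isotope $h$ to match them.

\vskip 6pt
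\noindent{\bf Step 2.} Let $N_1$ be a Seifert fibred piece, and let $N_2=h(N_1)$. Because they lie in $S^3$, their base orbifolds are planar. Their fibrations are unique up to isotopy, and essential annuli can be made vertical. Lemma \ref{maximal} gives controlled vertical annuli $\A_j$ that cut $N_j$ into fibred solid tori.

Make $h$ fibre-preserving. Then $h(\A_1)$ and $\A_2$ project to small systems of arcs $\alpha_1$ and $\alpha_2$ in the base of $N_2$. Remove discs about the cone points, and apply Lemma \ref{surf} to two small triangulations containing $\alpha_1$ and $\alpha_2$ respectively. This gives a homeomorphism $\psi$ of the base, fixed near the boundary and the cone points, such that $|\psi(\alpha_1)\cap\alpha_2|$ is controlled. Compose $h$ with the lift $\psi\times{\rm id}$.

Now $\A_2$ cuts $h(\A_1)$ into a controlled number of vertical annuli. Each is boundary-parallel in its solid torus, and its boundary curves are parallel to curves of $\partial\A_2$. So $h(\A_1)$ is isotopic to a controlled surface, which we normalise. Insert $\A_1$ and $h(\A_1)$.

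\vskip 6pt
\noindent{\bf Step 3.} In each hyperbolic piece $N$, insert the surface $\F$ from Proposition \ref{pieces}. By Corollary \ref{weight}, we may isotope both $\F$ and $h(\F)$ to be controlled.

\vskip 6pt
\noindent{\bf Step 4.} Insert the surfaces $S_X$ and $h(S_X)$. When $S_X$ is non-empty, $X$ is simple, so Corollary \ref{weight} applies again.

\vskip 6pt
\noindent{\bf Step 5.} Insert the annuli $\C$ in each $X'$. To see that they may be taken to be controlled, isotope them off the annuli $\A$ given by Lemma \ref{maximal}. They become boundary-parallel in $X'\cut\A$, with boundary curves parallel to $\partial\A$. The same argument applies to $h(\C)$.

\vskip 6pt
This completes $\Sigma_1$ and $\Sigma_2$. We identify them using $h$, and write $\Sigma$ for either. Its singular set is a union of disjoint circles, which divide it into \emph{faces}. The faces are incompressible in $M_1$, none is a disc, and their total Betti number is small. A curve in a face has two lengths, $\ell_1$ and $\ell_2$.

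We call the components of $S^3\cut\Sigma$ the \emph{chambers}. A chamber $Y$ is \emph{rigid} if it is a solid torus, a copy of $T^2\times I$, or a simple compression body as in Proposition \ref{pieces}. In that case $h|\partial Y$ is isotopic to a controlled map, by Lemma \ref{torus} or \ref{rigid}. Every other chamber is an $I$-bundle over a surface with $\chi<0$. Its involution $\iota$ is well defined up to isotopy, and changes both $\ell_1$ and $\ell_2$ by at most a controlled factor, by Lemma \ref{bundle}.

Say that a face is \emph{settled} if $\ell_2\leq K\ell_1$ on its curves. The faces of rigid chambers are settled. We make one last adjustment to $h$, using the following result, which is proved in Section 11.

\begin{proposition}\label{pA}
Let $\phi$ be a pseudo-Anosov map of an orientable surface $S$ with non-empty boundary. Let $\mu_1$ and $\mu_2$ be small filling collections of non-peripheral curves. Suppose that $i(a,\phi^kb)\leq K^{|k|+1}$ for all $k\in\mathbb Z$, whenever $a$ and $b$ lie in the same collection. Then there is an integer $k$ such that $i(\phi^ka,b)$ is controlled for all $a\in\mu_1$ and $b\in\mu_2$.
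\end{proposition}

\noindent{\bf Step 6.} Suppose that some $X$ is a whole hyperbolic piece $N$, and that $S_X$ is a fibre of $N$. The monodromy $\phi$ is pseudo-Anosov. It is given by the involutions of the two chambers in $N$, and so $\ell_j(\phi^{\pm1}c)\leq K\ell_j(c)$ for $j=1,2$. Let $\mu_j$ be a small filling collection with controlled $\ell_j$. By Lemma \ref{length}(1), Proposition \ref{pA} applies. Precompose $h$ with the time $k$ map of the suspension flow, extended to an isotopy of $S^3$ near $N$. This preserves $\Sigma$. Afterwards $\mu_1$ has controlled length in both senses, by Lemma \ref{length}(2). So the two copies of $S_X$ are settled.

\section{Proof of Theorem \ref{homeo}}

If $M_1$ is a solid torus or $T^2\times I$, then Lemmas \ref{torus}, \ref{rigid} and \ref{bundle} give a controlled homeomorphism $M_1\to M_2$ that is isotopic to $h$ on the boundary. We can then pass directly to the last paragraph of this section. So assume that we are in the setting of Section 9, and write $\ell=\ell_1+\ell_2$.

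\begin{lemma}\label{pants}
There is a multicurve $\Gamma\subset\Sigma$, containing the singular circles, that cuts the faces into annuli and pairs of pants, and for which $\ell(\Gamma)$ is controlled.
\end{lemma}

\begin{proof}
Begin with the singular circles. We add curves one at a time, multiplying $\ell(\Gamma)$ by at most $K$ each time. The number of steps is small, so this will suffice.

Let $Z$ be a large component of $\Sigma-\Gamma$. If its face is settled, then $Z$ is cut by a member of a fixed filling collection for that face, and this curve has controlled $\ell$. If $Z$ lies in the boundary of an $I$-bundle chamber and is cut by a curve $a$ of $\iota(\Gamma)$, then $\ell(a)\leq K\ell(\Gamma)$. In either case, Lemma \ref{length}(3) provides the next curve.

Suppose that large components remain, but that neither case applies to any of them. We will reach a contradiction. Each large $Z$ has $I$-bundle chambers on both sides. In such a chamber, $\Gamma$ does not cut $\iota(Z)$, so $\iota(Z)$ can be isotoped into a large component $Z'$. Applying the same reasoning to $Z'$, we see that $\iota(Z)$ is isotopic to $Z'$. So, after an isotopy, the $I$-bundles over the large components fit together to form a submanifold. Let $R$ be a component of it. This is a surface bundle or semi-bundle, lying in a hyperbolic piece $N$. Its fibre group $H$ is non-abelian and injects into $\pi_1(N)$.

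We claim that $\pi_1(R)$ injects into $\pi_1(N)$. If $R$ meets $\F$, put $S=\F$ and $W=N$. Otherwise, $R$ lies in some $X$, and we put $S=S_X$ and $W=X$. Here we use one copy of each surface, so $R$ meets $S$ transversely in fibres. If the claim fails, a component of the preimage of $R$ in the universal cover of $W$ is a cyclic stack of lifts of fibres, each invariant under $H$. No two of these lifts lie in the same lift of $S$. For $H$ contains elements whose axes in that plane cross, and so it cannot preserve two disjoint connected subsets. Hence a loop around the stack crosses some lift of $S$ exactly once. This is impossible, since that lift separates.

The tori $\partial R$ are therefore incompressible in $N$, and hence boundary-parallel. So $N$ is $R$ with collars attached, and $H$ is normal in $\pi_1(N)$. Now $H$ is the group of a subsurface of a component $S_0$ of $S$. A non-trivial finitely generated normal subgroup of $\pi_1(S_0)$ has finite index, so this subsurface is isotopic to $S_0$. In particular, $S_0$ has boundary, so $R$ misses $\F$ and $S_0=S_X$. The collars contain no closed essential surface, so $X=N$. Since $S_X$ is non-separating and its group is normal, it is a fibre. But then its copies were settled in Step 6, which is the required contradiction.
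\end{proof}

Realise $\Gamma$ as a controlled multicurve in both $\Sigma_1$ and $\Sigma_2$. Isotope $h$ so that it restricts to a controlled homeomorphism between these multicurves. By Lemma \ref{surf}, this restriction extends to a controlled homeomorphism $g\colon\Sigma_1\to\Sigma_2$ that matches the annuli and pairs of pants as $h$ does. Let $\Delta$ consist of the cores of these annuli and curves parallel to the boundaries of these pairs of pants. Then
$$h|\Sigma_1\simeq g\circ\tau^m$$
for some $m\in\mathbb Z^\Delta$, where $\tau^m$ denotes the product of Dehn twists about $\Delta$ with exponents $m$. It remains to replace $m$ by a controlled vector.

Let $Y$ be a chamber. The curves of $\Delta$ in $\partial Y$ are essential and include a pants decomposition of each component that is not a torus. For each isotopy class $c$ that they represent, let $t_{Y,c}(m)$ be the total exponent of twisting about $c$, with signs given by the boundary orientation of $Y$. This is a linear function of $m$ with bounded integer coefficients.

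\begin{lemma}\label{twists}
\begin{enumerate}
\item If $Y$ is rigid, or if $Y$ is an $I$-bundle and $c$ crosses $\iota(\Delta)$, then $|t_{Y,c}(m)|$ is controlled.
\item In the remaining case, $\iota(c)$ is represented in $\Delta$, and the quantity $|t_{Y,c}(m)+t_{Y,\iota c}(m)|$ is controlled.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau$ be a product of twists with exponents $t_c$ about disjoint non-parallel curves $c$. Ivanov \cite[Lemma 4.2]{Iv} proved that for any curve $a$,
$$i(\tau(a),a)\geq\sum_c(|t_c|-2)\,i(a,c)^2.$$
So if the twisting curves, $a$ and $\tau(a)$ all have controlled length, then $|t_c|$ is controlled for each $c$ that $a$ crosses.

In (1), some curve $a\subset\partial Y$ crossing $c$ has controlled $\ell_1$ and $\ell_2$. If $Y$ is rigid, any curve crossing $c$ with controlled $\ell_1$ will do. Otherwise, take $a$ in $\iota(\Delta)$. Then $\tau^m(a)\simeq g^{-1}h(a)$ has controlled $\ell_1$, and the inequality applies.

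In (2), $\iota(c)$ crosses no curve of $\Delta$, so it is isotopic to one. The classes of this type form an $\iota$-invariant multicurve. Absorbing the twists in (1) into $g$, we may write $h|\partial Y\simeq g'\tau'$, where $g'$ is controlled and $\tau'$ twists only about this multicurve. Let $\iota_1$ and $\iota_2$ be controlled representatives of $\iota$ in $\Sigma_1$ and $\Sigma_2$. Since $h\iota_1\simeq\iota_2h$, we have
$$\tau'\iota_1\tau'^{-1}\iota_1\simeq g'^{-1}\iota_2g'\iota_1.$$
The right-hand side is controlled. Because $\iota$ reverses orientation, the left-hand side is a product of twists whose exponent about $c$ is $t_{Y,c}(m)+t_{Y,\iota c}(m)$. Apply the inequality again.
\end{proof}

Consider the linear system in $m'\in\mathbb Z^\Delta$ stating that each linear function in Lemma \ref{twists} has the same value at $m'$ as at $m$. It has a small number of equations and unknowns, bounded coefficients and a controlled right-hand side. It has the solution $m$. A soluble integer linear system has a solution whose entries are at most the number of unknowns plus one, times the largest subdeterminant of the augmented matrix \cite{GS}. So there is a controlled solution $m'$.

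The map $g\tau^{m'}$ is controlled, and it is isotopic to $h\tau^{m'-m}$. On the boundary of a rigid chamber, $\tau^{m'-m}$ is isotopic to the identity. On the boundary of an $I$-bundle chamber, it is a product of pairs of opposite twists about $c$ and $\iota(c)$. Each such pair extends to a twist along a vertical annulus. Moreover, $h$ is isotopic to a bundle map on this chamber \cite[Lemma 3.5]{Wal}. So Lemmas \ref{rigid} and \ref{bundle} extend $g\tau^{m'}$ over all the chambers in $M_1$. The result is a controlled homeomorphism $M_1\to M_2$ that is isotopic to $h$ on the boundary.

Finally, the regular neighbourhoods of $L_1$ and $L_2$ have controlled product structures. Our homeomorphism takes meridians to meridians, and changes framings by controlled amounts. So on the boundary it is isotopic to the restriction of a controlled map between these neighbourhoods that takes $L_1$ to $L_2$, with the same orientations and labels as $h$. Joining the two maps by Lemma \ref{collar} completes the proof. \qed

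\section{Pseudo-Anosov monodromies}

In this section, we prove Proposition \ref{pA}. The plan is to move both collections by powers of $\phi$ until they are short in its singular Euclidean metric.

The stretch factor $\lambda$ is the growth rate of $i(a,\phi^ka)$, so $\lambda\leq K$. Collapse the boundary components of $S$ to punctures, and give the surface its singular Euclidean structure. Mark the punctures and singularities. Let $\tilde S$ be the connected cover, of degree at most two, that orients the foliations. It is a translation surface, which we scale to have area one. The map $\phi^2$ has a lift $\psi$ with derivative ${\rm diag}(\Lambda,\Lambda^{-1})$, where $\Lambda=\lambda^2$.

A \emph{saddle connection} is a straight segment between marked points, with none in its interior. In $\tilde S$, it has a displacement $(x(\sigma),y(\sigma))$. Both coordinates are non-zero, since otherwise the iterates of $\sigma$ would become arbitrarily short. We write ${\rm cr}(\sigma,\sigma')$ for the number of transverse interior crossings.

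Let $p(t)\in\mathbb Z[t]$ be the characteristic polynomial of $\psi$ on the first homology of $\tilde S$ relative to the marked points. Its degree $d$ is small. Both $\Lambda$ and $\Lambda^{-1}$ are simple roots, and all roots have modulus at most $\Lambda$. This is \cite[Theorem 5.3]{McM} for absolute homology, and the other roots are roots of unity.

\begin{lemma}\label{xy}
Let $\sigma$ and $\sigma'$ be saddle connections in $\tilde S$, and let $c=1+\max_{|k|<d}{\rm cr}(\sigma,\psi^k\sigma')$. Then
$$(Kc)^{-d}\leq|x(\sigma)\,y(\sigma')|\leq Kc.$$
\end{lemma}

\begin{proof}
Let $e^+$ and $e^-$ be the eigenvectors for $\Lambda$ and $\Lambda^{-1}$, normalised so that $x(e^+)=y(e^-)=1$. They are absolute classes, Poincar\'e dual to $\pm dy$ and $\pm dx$, so $e^+\cdot e^-=\pm1$. Put $p_\pm(t)=p(t)/(t-\Lambda^{\pm1})$. The chains $p_+(\psi)\sigma$ and $p_-(\psi)\sigma'$ are then cycles, representing $p'(\Lambda)x(\sigma)e^+$ and $p'(\Lambda^{-1})y(\sigma')e^-$. Their intersection number is
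$$J=\pm\,p'(\Lambda)\,p'(\Lambda^{-1})\,x(\sigma)\,y(\sigma')\neq 0.$$

Now compute $J$ by pushing the second cycle into general position. This creates at most four new crossings between any two saddle connections. So $J=\sum a_jb_kn_{jk}$, where the $a_j$ and $b_k$ are the coefficients of $p_+$ and $p_-$, and the $n_{jk}$ are integers with $|n_{jk}|\leq c+3$. The $a_j$ and $b_k$ are algebraic integers in $\mathbb Q(\Lambda)$, all of whose conjugates have modulus at most $(2\Lambda)^d$. Hence $J$ is an algebraic integer of degree at most $d$, all of whose conjugates have modulus at most $Kc$. Its norm is at least one in modulus, and so $(Kc)^{-d}\leq|J|\leq Kc$. In the same way, $|p'(\Lambda^{\pm1})|$ lies between $K^{-1}$ and $K$.
\end{proof}

Let $s$ be the least length of a saddle connection in $\tilde S$. Two straight segments shorter than $s/2$ cross at most once. For otherwise they would form a loop shorter than $s$, and this loop would be essential because $\tilde S$ is non-positively curved. Therefore
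\begin{equation}\label{cross}
{\rm cr}(\sigma,\sigma')=O(|\sigma|\,|\sigma'|/s^2).
\end{equation}
Apply Lemma \ref{xy} with both $\sigma$ and $\sigma'$ equal to a shortest saddle connection. By \eqref{cross}, $c=O(\Lambda^d)$, and so $s\geq K^{-1}$.

Represent each curve $a\in\mu_j$ by a Euclidean geodesic that is a concatenation of saddle connections. Transverse crossings between such geodesics at unmarked points are essential (see \cite{DLR}). So their number, counted with multiplicity, is at most the intersection number of the curves.

A family of pairwise non-crossing saddle connections has small cardinality. Hence $a$ uses only a small number of distinct ones. For the same reason, each of these, $\sigma$ say, crosses $\phi^k\sigma$ for some small $k>0$. If $a$ traverses $\sigma$ a total of $r$ times, then $r^2\leq i(a,\phi^ka)$. So $a$ is a concatenation of a controlled number of saddle connections.

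Let $\sigma$ and $\sigma'$ be lifts of any two saddle connections that appear in $\mu_j$. By hypothesis, the number $c$ in Lemma \ref{xy} is controlled. So $\max|x|\cdot\max|y|$ is controlled, where the maxima are taken over all such lifts. Applying $\phi$ multiplies one maximum by $\lambda$ and divides the other by $\lambda$. Hence there is an integer $k_j$ such that all the saddle connections in $\phi^{k_j}\mu_j$ have controlled length.

By \eqref{cross}, the geodesics representing $\phi^{k_1}\mu_1$ and $\phi^{k_2}\mu_2$ have a controlled number of transverse crossings. They pass through marked points a controlled number of times. Since the curves are simple, we may push them off the marked points so that each passage makes at most one turn. Each pair of passages then adds boundedly many crossings. So $i(\phi^{k_1}a,\phi^{k_2}b)$ is controlled for all $a\in\mu_1$ and $b\in\mu_2$, and we take $k=k_1-k_2$. \qed

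\end{document}
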